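\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}

\def\RR{{\mathbb R}}
\def\CC{{\mathbb C}}
\def\ZZ{{\mathbb Z}}
\def\g{{\mathfrak g}}
\def\M{{\mathcal M}}
\def\D{{\mathcal D}}
\def\K{{\mathcal K}}
\def\F{{\mathcal F}}
\def\tube{{\mathfrak T}}
\def\SL{{\rm SL}}
\newcommand{\no}[1]{{:}#1{:}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}[theorem]{Conjecture}

\title{From Four-Dimensional Vertex Algebras to Free Fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Globally conformal invariant Wightman theories in four spacetime dimensions, or equivalently unitary four-dimensional vertex algebras, have rational correlation functions. It has been asked since the work of Nikolov and Todorov whether this class contains an interacting model. We answer the question for theories with a stress-energy tensor. Every such theory of Bose fields with finite-dimensional energy eigenspaces is the fixed point subtheory, under a compact group, of finitely many massless free fields of helicity at most one. Nothing is assumed about the dimensions or spins of the generating fields, or about the number of conserved spin two currents. The proof extracts a massless charged sector from the twist two part of the product of two stress-energy tensors. It then obtains the gauge group from Doplicher-Roberts duality, and shows by projecting the stress-energy tensor that the resulting free subtheory is everything.
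\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A chiral conformal field theory has rational correlation functions, and for this reason it can be described by a vertex algebra. Nikolov and Todorov \cite{NT} found the condition with the same effect in four dimensions: a Wightman theory invariant under finite conformal transformations of compactified Minkowski space obeys the Huygens principle and has rational correlation functions. Such theories are called globally conformal invariant (GCI). Nikolov \cite{Nik} showed that they are the same as unitary four-dimensional vertex algebras. In the chiral case there are many models which are far from free. In this paper we show that in four dimensions there are none, as soon as a stress-energy tensor is present.

We begin with the axioms. Let $X$ be the quadric compactifying complex Minkowski space. The group $\SL(4,\CC)$ acts on $X$, and its Lie algebra $\g$ is that of conformal vector fields. The {\bf cone} of $x\in X$ is the hypersurface of points null separated from $x$. Complex conjugation $x\mapsto\bar x$ extends to $X$. It exchanges the forward tube $\tube$ with the backward tube, and the cone of a point of one tube misses the closure of the other. Put $x_*=(i,0,0,0)\in\tube$. Besides the Minkowski chart of $X$ we use the {\bf compact chart} $z\in\CC^4$. There $x_*=0$, $\bar x_*=\infty$, the conformal Hamiltonian $H$ is the dilation, and the unit sphere $S^3\subset\RR^4$ is a Cauchy surface. For $\xi\in\g$ let $\xi_z$ be its image under the translation taking $z$ to $0$.

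A {\bf GCI theory} consists of a space $V$ and fields $a(z)$, linear in $a\in V$, with correlation functions $\langle a_1(z_1)\cdots a_n(z_n)\rangle$ subject to the following conditions.
\begin{itemize}
\item {\it State space.} $V=\bigoplus_{n\geq0}V_n$ is a unitary $\g$-module containing only integer spins. $H=n$ on $V_n$, $\dim V_n<\infty$, $V_0=\CC\Omega$ and $\Omega(z)=1$.
\item {\it Rationality.} The correlation functions are symmetric and rational. Their poles lie on $(z_i-z_j)^2=0$ and have order bounded in terms of $a_i$ and $a_j$ alone.
\item {\it Covariance.} The correlation functions are invariant under the variations $[\xi,a(z)]=(\xi_za)(z)$, $\xi\in\g$, and translations act as derivatives. This action integrates to $\SL(4,\CC)$, so the correlation functions are defined in every chart of $X$, with poles only at null separation.
\item {\it Operator products.} The Laurent coefficients in $t$ of $a(z+ty)b(z)$ are fields $c(z)$, $c\in V$.
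\item {\it Unitarity.} There is an antilinear involution $\dagger$ taking fields at $x$ to fields at $\bar x$, which conjugates the correlation functions and satisfies $\langle a(0)^\dagger b(0)\rangle=(a|b)$.
\end{itemize}
A {\bf stress-energy tensor} is a Hermitian primary field $T_{\mu\nu}$ of dimension $4$, symmetric, traceless and conserved, which generates the conformal transformations. This means that the {\bf flux} of the current $\xi^\nu T_{\mu\nu}$ through a small sphere $z+rS^3$ acts on each $a(z)$ as $[\xi,\cdot\,]$.

For the examples, let $E=\bigoplus_{|h|\leq1}E_h$, $h\in\frac12\ZZ$, be a finite-dimensional Hilbert space with an antiunitary involution taking $E_h$ to $E_{-h}$. Let $\F(E)$ be the theory of Wick polynomials in massless free fields, with multiplicity space $E_h$ in helicity $h$. These are scalar, Weyl and Maxwell fields. Let $G$ be a compact group of unitaries of $E$ preserving the grading and the involution. If the fixed point theory $\F(E)^G$ is bosonic, it is a GCI theory with a stress-energy tensor. Our result is the converse.

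\begin{theorem}\label{main}
Every four-dimensional GCI theory with a stress-energy tensor is isomorphic to $\F(E)^G$ for some $E$ and $G$ as above. In particular all of its fields are Wick polynomials in finitely many massless free fields.
\end{theorem}

The search for a non-free model began in \cite{NST02,NST03}, with the hope of describing the observables of a conformal gauge theory. Nikolov, Stanev and Todorov \cite{NST02} and Nikolov, Rehren and Todorov \cite{NRT} proved that scalar GCI fields of dimension $2$ are sums of products of free fields. For higher dimensions \cite{NRT} found a rational six-point structure that free fields do not produce, so that a proof must use positivity in an essential way. Bakalov, Nikolov, Rehren and Todorov \cite{BNRT07,BNRT08} showed that scalar bilocal fields which obey the Huygens principle and free commutation relations come from free fields with a compact gauge group. Stanev \cite{Sta} studied rational four-point functions of currents, and Tanimoto \cite{Tan} proved that massless scalar particles split off from a GCI net. Massless particles, however, need not occur in $V$ at all.

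A second line of work starts from higher spin currents. Maldacena and Zhiboedov \cite{MZ} in three dimensions, and Alba and Diab \cite{AD} in higher dimensions, argued that such currents have free correlation functions when the spin two current is unique, see also \cite{BPST}. Those arguments do not need rationality, but they are at the physical level of rigour and concern the currents only. To our knowledge Theorem \ref{main} is new even for the subtheory generated by $T$.

One step of our proof comes from the chiral work of Carpi, Kawahigashi, Longo and Weiner \cite{CKLW}, continued for instance in \cite{HT,CGG}. They showed that unitary vertex algebras can be analyzed with the structure theory of algebraic quantum field theory. In particular, the orthogonal projection onto a unitary subalgebra splits the conformal vector into two commuting parts \cite[Sect.~5.4]{CKLW}, and duality for compact groups describes subalgebras \cite[Sect.~7]{CKLW}. We carry the projection over to four dimensions. We work directly with rational functions, and so we need no energy bounds.

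In Sect.~\ref{secM} we define multilocal fields which behave like a massless field at each of their points. They form a symmetric tensor category, and the Doplicher-Roberts theorem shows that they generate a subtheory $W\simeq\F(E)^G$. The main new step, in Sect.~\ref{secExist}, is that such fields exist. We take a twist two state created at two null separated points and send one point to infinity. This is the ``particle behind the moon'' device of Haag and Kastler \cite{HK}, guided by the two-particle picture of large spin states \cite{AM,FKPS,KZ}. The escaping part takes away one unit of twist, so what remains has twist one and is massless. In Sect.~\ref{secBack} we project $T$ onto $W$ and prove that $W=V$. Sects.~\ref{secPrel1} and \ref{secPrel2} contain preliminaries.

\section{Preliminaries on representations and free fields}\label{secPrel1}

\subsection{Positive-energy representations}\label{subRep}

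By Mack's classification \cite{Mack}, a nontrivial irreducible unitary lowest weight $\g$-module is labelled by $(\Delta;j_1,j_2)$. Its {\bf twist} $\Delta-j_1-j_2$ is at least $1$ if $j_1j_2=0$, and at least $2$ otherwise. The modules of twist $1$ are the {\bf massless} modules $S_h$, with helicity $h=j_1-j_2$ and $\Delta=|h|+1$.

In the Minkowski chart put $u=x^0+x^3$, $v=x^0-x^3$, $w=x^1+ix^2$ and $\bar w=x^1-ix^2$, so that $x^2=uv-w\bar w$. Two commuting copies $\SL_u$, $\SL_v$ of $\SL(2,\RR)$ preserve the plane $w=\bar w=0$ and act there by M\"obius transformations of $u$ and of $v$. Let $\bar L_0$ and $L_0$ be their positive compact generators fixing $x_*$, and let $J$ generate the rotations of $w$. Then $H=L_0+\bar L_0$, and {\it the least eigenvalue of $L_0$ in an irreducible module is half its twist}.

Realize the real conformal algebra as ${\mathfrak{su}}(2,2)$, acting on $\CC^2_v\oplus\CC^2_u$ with a Hermitian form $\langle\cdot,\cdot\rangle$ of signature $(1,1)$ on each summand. For $p,q\in\CC^4$ let $\{p,q\}\in\g$ be the traceless part of $p\langle q,\cdot\rangle$. Then $\{p,q\}^*=\{q,p\}$ and
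\begin{equation}\label{gl4}
[\{p,q\},\{p',q'\}]=\langle q,p'\rangle\{p,q'\}-\langle q',p\rangle\{p',q\}.
\end{equation}
Choose orthogonal $e_\pm\in\CC^2_v$ of norm $\pm1$ with $2L_0=\{e_+,e_+\}+\{e_-,e_-\}$, and put $L_{-1}=\{e_+,e_-\}=L_1^*$. For a null vector $n\in\CC^2_u$ put
$$a_n=\{e_+,n\},\qquad b_n=\{n,e_-\},\qquad Z_n=\{n,n\}.$$
The elements $a_n$, $b_n$ raise $L_0$ by $\frac12$. They are the creation operators of two commuting oscillators, and
\begin{equation}\label{osc}
\begin{gathered}
{}[a_n^*,a_n]=[b_n^*,b_n]=Z_n,\qquad [L_1,L_{-1}]=2L_0,\\
[L_1,a_n]=b_n^*,\qquad [L_1,b_n]=a_n^*.
\end{gathered}
\end{equation}
$Z_n$ commutes with all of these elements. We choose $n$, $n'$ so that $iZ_n$ and $iZ_{n'}$ act on the plane as $\partial_u$ and $u^2\partial_u$, and we write $P=Z_n$. The vector fields $a_n$, $b_n$ are combinations of transverse translations and null rotations, so they have no $\partial_v$ component. The $\partial_v$ component of $L_{-1}$ is a nonzero multiple of $(v+i)^2$.

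\begin{lemma}\label{weil}
Let $\psi$ be a vector in a unitary $\g$-module annihilated by $L_1$, $a_n^*$, $b_n^*$, and let $\chi=(L_{-1}P-a_nb_n)\psi$. Then $L_1\chi=(2L_0-1)P\psi$ and $\|\chi\|^2=(P\psi|(2L_0-1)P\psi)$.
\end{lemma}
\begin{proof}
Eq.~(\ref{osc}) gives the first formula and $a_n^*\chi=b_n^*\chi=0$. Hence $\|\chi\|^2=(P\psi|L_1\chi)$.
\end{proof}

\subsection{Massless free fields}\label{subFree}

Let $S=\bigoplus_hS_h$, and fix an orthonormal basis $\{s_m\}$ of vectors with definite energy and helicity. Let $D(s,z;s',z')$, $s,s'\in S$, be the free two-point function. It pairs $S_h$ with $S_{-h}$.

A {\bf massless solution} is a function $f(s;z)$, linear in $s\in S_h$, on which differentiation in $z$ agrees with the action of the translations on $s$. For $s$ of lowest energy this is the usual massless field equation, and $f(s;\cdot)$ is harmonic. If $f$ is meromorphic near $z_0$ with a pole only on the cone of $z_0$, the expansion in spherical harmonics gives a unique decomposition
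\begin{equation}\label{modes}
f(s;z)=\sum_mD(s,z;s_m,z_0)\,\alpha_mf+f_{\rm reg}(s;z).
\end{equation}
Here the sum is finite and $f_{\rm reg}$ is holomorphic at $z_0$. We put $\alpha_m^\dagger f=f_{\rm reg}(s_m;z_0)$. The quantities $\alpha_mf$ and $\alpha_m^\dagger f$ are the Laurent coefficients of $f$ at $z_0$. For a free field they are the annihilation and creation operators of $s_m$.

Whenever objects of half-integer helicity are permuted, the usual Fermi sign is understood. With this convention all signs below are the ones valid for free fields.

\subsection{Duality for compact groups}

We use the following theorem of Doplicher and Roberts \cite[Thm.~6.1]{DR}.

\begin{theorem}\label{DRthm}
Consider a strict symmetric tensor C*-category with subobjects, direct sums and simple unit, with symmetry $\varepsilon$. Assume that every object has a conjugate, with a solution $(R,\bar R)$ of the conjugate equations such that $\bar R=\varepsilon R$. Then it is equivalent, as a symmetric tensor C*-category, to the category of finite-dimensional unitary representations of a compact group.
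\end{theorem}

\section{Preliminaries on rational correlation functions}\label{secPrel2}

From now on $V$ is a GCI theory with stress-energy tensor $T$. The letter $Y$ denotes a product of fields.

An {\bf insertion} is a finite sum of iterated Laurent coefficients, at $t_1=0,\dots,t_r=0$, of expressions
$$f(t)\,a_1(x_1(t))\cdots a_k(x_k(t)).$$
Here $f$ and the points $x_i$ are rational in $t$, and the points are not identically null separated. The coefficients are taken inside correlation functions. The iterated limits in $X$ of the $x_i(t)$ are the {\bf anchors} of the expression. Two insertions are equal if they have the same correlation functions with all $Y$. Insertions may depend rationally on further variables.

\begin{lemma}\label{ins}
Let $\Phi$ be an insertion.
\begin{itemize}
\item[$(i)$] $\langle\Phi\,a(y)Y\rangle$ is rational. Its poles in $y$ lie on the cones of the anchors and of the points of $Y$. The order at the anchors is bounded independently of $Y$.
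\item[$(ii)$] If no anchor of $\Phi$ is null separated from an anchor of $\Psi$, then $\Phi\Psi=\Psi\Phi$ is an insertion. It vanishes if $\Phi=0$.
\item[$(iii)$] If $\langle\Phi\,a(y)\rangle=0$ for all $a\in V$, then $\Phi=0$.
\item[$(iv)$] Suppose that the only cone on which $\Phi$ produces poles is that of $0$, and that $\Phi$ is homogeneous for $H$. Then $\Phi=b(0)$ for some $b\in V$. If $\Phi$ produces no poles it is a scalar.
\item[$(v)$] If the anchors lie in $\tube$, then $\langle\Phi^\dagger\Phi\rangle\geq0$.
\end{itemize}
\end{lemma}
\begin{proof}
Use a chart containing the anchors. After multiplication by a fixed power of $\prod_{i<j}(x_i-x_j)^2$, a correlation function is holomorphic for $x_i$ near the anchors, provided that the other points avoid their cones. The Laurent coefficient is then a fixed combination of derivatives at the anchors. This proves $(i)$ and the first part of $(ii)$. The second part holds because $\langle\Phi\Psi Y\rangle$ is a Laurent coefficient of correlation functions of $\Phi$ with fields.

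For $(iii)$, expand $Y$ by operator products around a generic point. For $(iv)$, the functional $a\mapsto\langle a(0)^\dagger\Phi\rangle$ is supported on a single $V_n$, so it equals $(\cdot|b)$ for some $b$. Then all Taylor coefficients of $\langle(\Phi-b(0))a(y)\rangle$ at $y=\infty$ vanish, and $(iii)$ applies. If there are no poles, then for primary $a\perp\Omega$ the function $\langle\Phi\,a(y)\rangle$ is a polynomial vanishing at infinity, and $(iii)$ applies again.

For $(v)$, clear the denominators within a product $Y$ and within $Y^\dagger$. The resulting kernel $\langle Y^\dagger Y\rangle$ is sesquiholomorphic on $\tube^k\times\tube^k$. It is positive definite near $x_*$ by the last two axioms, and hence everywhere.
\end{proof}

By $(v)$, insertions anchored in $\tube$ are vectors in the Hilbert space completion of $V$. Note also that if the only pole of $a(y)$ through $y=z$ is on the cone of $z$, then each Laurent coefficient of $a(z+ty)$ lies in a fixed finite-dimensional space of functions of $y$. It is therefore determined by finitely many directions $y$. So fluxes, and likewise the operations $\alpha_m$, $\alpha_m^\dagger$, take insertions to insertions.

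A {\bf subtheory} $W\subset V$ is a $\g$-submodule containing $\Omega$ and closed under $\dagger$ and operator products. An insertion {\bf belongs to} $W$ if $\langle\Phi\,a(y)\rangle=0$ for all $a\in W^\perp$. This is so when it is built from fields of $W$. By Lemma \ref{ins} $(iii)$ we have the following principle.

\begin{lemma}\label{transfer}
An insertion belonging to $W$ vanishes if its correlation functions with the fields of $W$ vanish.
\end{lemma}

\section{Massless multilocal fields and the gauge group}\label{secM}

\subsection{Definition and products}

Call a family of insertions depending rationally on points $z_1,\dots,z_k$ {\bf multilocal} if its correlation functions with fields have poles only where two of the points, $z_i$ or points of fields, are null separated. Thus any further anchors are invisible. Suppose that such a family $\Phi(r)$ is linear in a label $r$ from a $\g$-module $R$. We say that it has an {\bf end of type $R$} at $z_i$ if
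\begin{itemize}
\item[(a)] differentiation in $z_i$ agrees with the action of translations on $r$;
\item[(b)] the flux of $\xi^\nu T_{\mu\nu}$ around $z_i$ takes $\Phi(r)$ to $\Phi(\xi_{z_i}r)$, for all $\xi\in\g$.
\end{itemize}
For example $a(z)$ has an end of type $V$. The function $D$, viewed as a scalar insertion, satisfies (a) but not (b).

\begin{definition}
{\rm $\M(h_1,\dots,h_k)$ is the space of multilocal families with ends of types $S_{h_1},\dots,S_{h_k}$ at $z_1,\dots,z_k$. We write $\M_k$ for the direct sum of these spaces and call its elements {\bf massless multilocal fields}.}
\end{definition}

By Lemma \ref{ins} $(iv)$, $\M_0=\CC$. In $\F(E)^G$, each invariant tensor in $E^{\otimes k}$ gives an element of $\M_k$, namely the corresponding product of $k$ free fields.

The fluxes around all points of a correlation function add up to zero. Hence each $F\in\M_k$ is covariant under $\g$, and so under $\SL(4,\CC)$. In particular it decays when one end tends to infinity. We can permute the ends of $F$. Applying $\dagger$ and reversing their order gives an involution $F\mapsto F^*$.

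\begin{lemma}\label{product}
The product $F\otimes F'$ of $F\in\M_k$ and $F'\in\M_l$ is defined and lies in $\M_{k+l}$.
\end{lemma}
\begin{proof}
By covariance we may move the expression for $F'$ by a generic group element. Then Lemma \ref{ins} $(ii)$ defines the product for generic positions, and shows that it inherits (a), (b) and covariance.

Consider a polar hypersurface which involves the points of $F$. As in Lemma \ref{ins} $(i)$, either it is one of the permitted ones, or it says that a single $z_i$ lies on the cone of an anchor of $F'$. In the second case covariance forces it to involve the points of $F'$. Exchanging the roles of $F$ and $F'$, it involves a single $z_j'$. The only invariant hypersurface in $X\times X$ is that of null pairs. A pole at a field $a(y)$ which involves neither set of points is permitted for the same reason.
\end{proof}

\subsection{Contractions}

Suppose that $\Phi$ has a massless end at $z$ and an end of type $R$ at $z_0$, and apply Eq.~(\ref{modes}). The flux around $z_0$ of $\alpha_m\Phi$ comes from the sum of the fluxes around $z$ and $z_0$ in $\Phi$, and the same holds for derivatives. Therefore
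\begin{equation}\label{newend}
\text{$(\alpha_m\Phi)_m$ has an end of type $S^*\otimes R$ at $z_0$,}
\end{equation}
where $S^*$ is the graded dual of $S$.

\begin{lemma}\label{contraction}
For $F\in\M_k$ and $i\neq j$ there is a unique $C_{ij}F\in\M_{k-2}$, depending on the remaining ends only, such that $F-D_{ij}\,C_{ij}F$ has no pole on $(z_i-z_j)^2=0$. Here $D_{ij}$ is the function $D$ at the ends $i$, $j$.
\end{lemma}
\begin{proof}
Write $z=z_i$, $z_0=z_j$, and first take labels of lowest energy at these ends. In any correlation function the singular part in Eq.~(\ref{modes}) has the form $c(\partial_z,z_0)(z-z_0)^{-2}$. Here $c(p,z_0)=\sum_dc_d(p,z_0)$ is a polynomial on the cone $p^2=0$, and $c_d$ is homogeneous of degree $d$. The singular part is harmonic in $z_0$, which means that
$$2\,p\cdot\partial_{z_0}c_d=\Box_{z_0}c_{d+1}.$$
We claim that $c_d$ has no poles in $z_0$, by descending induction on $d$. A pole of order $q\geq1$ along $f=0$, with leading coefficient $\gamma(p)$, gives the left side a pole of order $q+1$ with coefficient proportional to $(p\cdot\partial f)\gamma(p)$. This is nonzero, since the cone is irreducible. But the right side has no pole, and the claim follows. By (a) it extends to all labels.

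In particular $\alpha_mF$ has no pole with $T$ at $z_0$, so all fluxes around $z_0$ vanish. By (\ref{newend}), $\alpha F$ is $\g$-invariant in its label from $S^*_{-h_i}\otimes S_{h_j}$ and independent of $z_0$. By Schur's lemma it is zero unless $h_j=-h_i$, and then it is the canonical pairing times a family $C_{ij}F$. The other ends keep properties (a) and (b).
\end{proof}

Contractions of disjoint pairs commute with each other and with taking products. Since $\langle F\rangle$ decays in $z_1$, it equals the sum of its singular parts. This is Wick's rule
\begin{equation}\label{wick}
\langle F\rangle=\sum_{j>1}D_{1j}\langle C_{1j}F\rangle.
\end{equation}
Define $\no F=\sum_\pi(-1)^{|\pi|}D_\pi C_\pi F$, where $\pi$ runs over the sets of disjoint pairs of ends. It has no poles between its points. By Lemma \ref{ins} $(iv)$ its value at $z_1=\dots=z_k=0$ is a vector $\no F(r_1,\dots,r_k)\in V$, and this defines a $\g$-linear map $S^{\otimes k}\to V$. By (a) these vectors give all Taylor coefficients of $\no F$.

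For $F,F'\in\M_k$ let $(F,F')\in\CC$ be obtained from $F^*\otimes F'$ by contracting each end of $F'$ with the corresponding end of $F^*$.

\begin{lemma}\label{positive}
If $\no F=0$ then $F=0$. The form $(\cdot,\cdot)$ is positive definite. Only helicities $|h|\leq1$ occur, and $\dim\M_k<\infty$.
\end{lemma}
\begin{proof}
The translation flux around $z_i$ acts as $\partial_{z_i}$ on the terms of $\no F$ in which $i$ is unpaired, and as zero on the others. So the difference between $\partial_{z_i}\no F$ and this flux is $-\sum_j(\partial_{z_i}D_{ij})\no{C_{ij}F}$. If $\no F=0$, looking at the poles in $z_i$ gives $\no{C_{ij}F}=0$ for all $i,j$. By induction on $k$ all $C_{ij}F$ vanish, and so $F=\no F=0$.

Different helicity patterns are orthogonal, so let $F\in\M(h_1,\dots,h_k)$. Choose distinct basis vectors $r_i\in S_{h_i}$. In the Wick expansion of the squared norm of $\no F(r_1,\dots,r_k)$ only one pairing survives, and
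\begin{equation}\label{norm}
\|\no F(r_1,\dots,r_k)\|^2=(F,F).
\end{equation}
So the form is positive semidefinite. For arbitrary labels the left side is a combination of the numbers $(F,\sigma F)$, with $\sigma$ a permutation. If $(F,F)=0$ these all vanish by the Schwarz inequality, whence $\no F=0$ and $F=0$. Eq.~(\ref{norm}) now embeds $\M(h_1,\dots,h_k)$ in some $V_n$.

The bound on $h$ is the Weinberg-Witten theorem \cite{WW}, which is immediate here. Let $F\neq0$ have an end of helicity $h$. Contracting the other ends of $F\otimes F^*$ gives $B\in\M(h,-h)$ with $\langle B\rangle\neq0$. By (b), $\langle\no B\,T(y)\rangle=\langle B\,T(y)\rangle\neq0$. Hence $S_h\otimes S_{-h}$ maps onto the irreducible module generated by $T$, and $2|h|+2\leq4$.
\end{proof}

\subsection{The free subtheory}

Let $W\subset V$ be the span of all vectors $\no F(r_1,\dots,r_k)$, $F\in\M_k$, $k\geq0$. By Lemmas \ref{product} and \ref{contraction} their operator products are given by Wick's theorem, so $W$ is a subtheory. Every $F\in\M_k$ can be expanded in fields of $W$ and belongs to $W$.

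\begin{theorem}\label{freepart}
There is $e=e^*\in\M_2$, symmetric in its ends, whose contraction with any end of any $F\in\M_k$ gives back $F$. Moreover $W\simeq\F(E)^G$ for some $E$ and $G$ as in the introduction.
\end{theorem}
\begin{proof}
Contraction makes $\M_2$ a finite-dimensional $*$-algebra with a faithful positive trace. So it has a unit $e=e^*$. The exchange of ends is an antiautomorphism and therefore fixes $e$. For $F\in\M_k$ let $F'=F-eF$, where $e$ acts on one chosen end. Contracting the other ends of $F'\otimes F'^*$ gives $B\in\M_2$ with $eB=0$. Then $B=0$, its trace $(F',F')$ is zero, and $F'=0$.

Consider the category with objects $n\in\ZZ_{\geq0}$ and ${\rm Hom}(m,n)=\M_{n+m}$. Composition is contraction, and the tensor product is given by Lemma \ref{product}. The identities and the symmetry $\varepsilon$ are made of copies of $e$. By Lemma \ref{positive} this is a symmetric tensor C*-category with simple unit. The object $1$ is self-conjugate with $R=\bar R=e=\varepsilon e$. After adjoining subobjects and direct sums, Theorem \ref{DRthm} applies.

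We obtain a compact group $G$, a representation $E$ corresponding to the object $1$, and isomorphisms $\M_k\simeq(E^{\otimes k})^G$. They respect products, permutations, contractions and adjoints. The helicity components of $e$ give the grading of $E$, and $e$ itself gives the involution. By Eq.~(\ref{wick}) the massless multilocal fields have the same correlation functions as the corresponding products of free fields. The normal ordered Taylor coefficients of the latter span $\F(E)^G$. This gives the isomorphism.
\end{proof}

\section{Existence of massless multilocal fields}\label{secExist}

So far $W$ could be $\CC\Omega$. This section is devoted to the following result.

\begin{theorem}\label{exist}
Let $V\neq\CC\Omega$ be a GCI theory generated by its stress-energy tensor. Then $\M_1\neq0$ or $\M_2\neq0$.
\end{theorem}

A massless submodule of $V$ gives a nonzero element of $\M_1$, so we assume that there is none. Twists in $V$ are integers, and hence
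\begin{equation}\label{gap}
L_0\geq1\quad\text{on }\Omega^\perp.
\end{equation}
We work in the Minkowski chart and write $(u,v)$ for points of the plane $w=\bar w=0$.

\subsection{A bilocal field of twist two}

On the plane, each component of $T$ in the null frame is quasi-primary for $\SL_u\times\SL_v$, with weights $(\kappa,4-\kappa)$ and $1\leq\kappa\leq3$. For $T_{uu}$ we have $\kappa=3$.

There are components $A_1$, $A_2$ such that $\langle A_1A_2T_{uu}\rangle\neq0$ on the plane. Otherwise put three points on the time axis. Rotations fix them, and the rotated copies of $T_{uu}$ span all components of $T$. So $\langle TTT\rangle$ would vanish on the time axis, and by covariance everywhere. This contradicts the flux condition, as $\langle TT\rangle\neq0$.

Let $\kappa_1$, $\kappa_2$ be the $\SL_u$ weights of $A_1$, $A_2$. Expand
$$A_1(u_1,i)A_2(u_2,v)-\langle A_1(u_1,i)A_2(u_2,v)\rangle$$
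at $v=i$. By Eq.~(\ref{gap}) and $\SL_v$ covariance the lowest possible power is $(v-i)^{\kappa_1+\kappa_2-7}$. Let $B(u_1,u_2)$ be its coefficient. This insertion is $\SL_u$ covariant with weights $\kappa_1$, $\kappa_2$. For ${\rm Im}\,u_j>0$ it is an eigenvector of $J$ with $L_0=1$. By Eq.~(\ref{gap}) it is annihilated by all elements of $\g$ which lower $L_0$. Put
$$\Gamma_Y=\langle B(u_1',u_2')^\dagger\,Y\,B(u_1,u_2)\rangle,$$
and let $k_j$ be the order of the pole of $\Gamma_1$ along $u_j=\bar u_j'$.

\begin{lemma}\label{order}
We have $k_j\geq1$, and the leading coefficient of $\Gamma_1$ along $u_j=\bar u_j'$ is a nonzero monomial in the differences of the variables. For every $Y$ the pole of $\Gamma_Y$ there has order at most $k_j$.
\end{lemma}
\begin{proof}
The two cases are alike and we take $j=2$. By covariance $\Gamma_1$ is a monomial times a rational function of the cross ratio, which gives the form of the leading coefficient.

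Pass to the disc coordinate $\zeta=(u-i)/(u+i)$ and put $\zeta_1=0$. The Laurent coefficients of $B$ in $\zeta_2$ are mutually orthogonal. Thus $\|B\|^2$ is a rational function of $|\zeta_2|^2$, with finite poles at most at $0$ and $1$. The scalar product of $T_{uu}(\zeta)$ with $B$ is a nonzero multiple of
$$\zeta_2^{3-\kappa_1-\kappa_2}(1-\bar\zeta\zeta_2)^{-(3+\kappa_2-\kappa_1)}.$$
Since $3+\kappa_2-\kappa_1\geq1$, infinitely many Laurent coefficients of $B$ are nonzero. So there is a pole at $1$, and $k_2\geq1$.

The orders of the $\Gamma_Y$ are bounded by the rationality axiom. Let $k$ be the largest. Let $u_2=u_2'$ tend to a real point from above. The limit of $({\rm Im}\,u_2)^k\Gamma_{Y'^\dagger Y}$ is a positive semidefinite form in the pairs $(Y,u_1)$, for $Y$ located in $\tube$. If $k>k_2$, the pairs $(1,u_1)$ are null vectors. By the Schwarz inequality the coefficient of order $k$ then vanishes for all $Y$, which is a contradiction.
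\end{proof}

\subsection{Sending one point to infinity}

In the coordinate $\epsilon=-1/u_2$ the family $\psi(u,\epsilon)=\epsilon^{-2\kappa_2}B(u,-1/\epsilon)$ is regular at $\epsilon=0$. For $\delta>0$ put $\psi_\delta(u)=(2\delta)^{k_2/2}\psi(u,i\delta)$ and define
\begin{equation}\label{omega}
\omega_{u',u}(Y)=\lim_{\delta\to0}\langle\psi_\delta(u')^\dagger\,Y\,\psi_\delta(u)\rangle.
\end{equation}
By Lemma \ref{order} this is the coefficient of $(i/(\epsilon-\bar\epsilon'))^{k_2}$ at $\epsilon=\bar\epsilon'=0$. So $\omega$ is given by an insertion. Its anchors are $(u,i)$, $(\bar u',-i)$, and two points at infinity whose cones are the hyperplanes $v=\pm i$. The form of $\Gamma_1$ shows that $\omega_{u',u}(1)$ is a nonzero multiple of $(u-\bar u')^{-k_1}$.

The next identity is a wave equation for the part of the state that stays behind.

\begin{lemma}\label{wave}
$i\partial_u\,\omega_{u',u}([L_{-1},Y])=\omega_{u',u}([b_n,[a_n,Y]])$.
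\end{lemma}
\begin{proof}
Let $a'$, $b'$, $Z$ be the elements attached to the null vector $\delta^{1/2}n'$. On $\psi(u,\epsilon)$ the elements $P$, $\{n,n'\}$, $\{n',n\}$ act by first order differential operators, whose $\partial_\epsilon$ coefficients vanish at $\epsilon=0$. The element $Z$ acts as $-i\delta\partial_\epsilon$ plus $\delta$ times an operator in $u$. Hence any monomial in these four elements, applied to $\psi_\delta$, leaves the expression in Eq.~(\ref{omega}) bounded. In the limit $P$ becomes $-i\partial_u$, and a single factor $Z$ becomes the number $k_2/2\neq0$.

Consider
$$\chi_\delta=(L_{-1}PZ-a_nb_nZ-a'b'P)\,\psi_\delta(u).$$
Compute $\|\chi_\delta\|^2$ by moving the elements which lower $L_0$ to the right, where they annihilate $\psi_\delta$. By Eq.~(\ref{gl4}), a commutator between an element attached to $n$ and one attached to $\delta^{1/2}n'$ carries a spare factor $\delta^{1/2}$. By the preceding paragraph it contributes $o(1)$. So up to $o(1)$ we may treat the two pairs of oscillators as commuting. The computation of Lemma \ref{weil}, now with two pairs, gives
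$$\|\chi_\delta\|^2=(PZ\psi_\delta|(2L_0-2)PZ\psi_\delta)+o(1)=o(1).$$

For $Y$ in the backward tube the vectors $Y^\dagger\psi_\delta(u')$ are bounded. Hence $\langle\psi_\delta(u')^\dagger Y\chi_\delta\rangle\to0$. Move the raising elements to the left through $Y$, where they annihilate $\psi_\delta(u')^\dagger$. The third term is $O(\delta)$, because $[b',[a',Y]]$ is $\delta$ times a fixed sum of products of fields. The first two terms give the assertion multiplied by $k_2/2$. It extends to all positions of $Y$ by rationality.
\end{proof}

\begin{lemma}\label{nopole}
There is $N$ such that, for all products $Y$ of components of $T$, the function $\partial_{\bar u'}^N\partial_u^N\omega_{u',u}(Y)$ has no poles on the hyperplanes $v=\pm i$.
\end{lemma}
\begin{proof}
Fix the number of factors of $Y$ and one of its points. Let $p_l$ be the largest order of the pole of $\partial_u^l\omega(Y)$ on $v=i$ at this point, over all choices of components. Then $p_{l+1}\leq p_l$, and $p_0$ has a uniform bound by Lemma \ref{ins} $(i)$. The vector fields $a_n$, $b_n$ are tangent to the hyperplane, while $L_{-1}$ is transverse to it. If $p_{l+1}\geq1$, the $l$-th derivative of Lemma \ref{wave} therefore gives $p_{l+1}+1\leq p_l$. So the pole disappears after $p_0$ steps. The case $v=-i$ is the complex conjugate one.
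\end{proof}

\subsection{The charged sector}

The differentiated kernel is still positive. It defines a Hilbert space $\K$, generated by vectors $Y\eta(u)$ with ${\rm Im}\,u>0$ and $Y$ a product of components of $T$ in $\tube$, such that
$$(Y'\eta(u')|Y\eta(u))=\partial_{\bar u'}^N\partial_u^N\omega_{u',u}(Y'^\dagger Y).$$
We have $\eta(u)\neq0$ since $k_1\geq1$.

By Lemma \ref{nopole} we can take fluxes of $T$ through small nested spheres around $(u,i)$. They define vectors $Q_{\xi_1}\cdots Q_{\xi_r}\eta(u)$, whose span we call $\D$. The outermost sphere can be deformed to a real Cauchy surface without meeting a pole, as one sees in a compact chart centred at $(u,i)$. Hence the $Q_\xi$ are well defined operators on $\D$, and $Q_\xi^*=Q_{\xi^*}$ there. The flux of $T$ around $T$ is its conformal variation, so $Q$ is a unitary representation of $\g$. We still have to show that it is not trivial, since all the energy might have escaped.

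\begin{lemma}\label{charges}
\begin{itemize}
\item[$(i)$] $Q_\xi\eta(u)=0$ whenever $\xi$ lowers $L_0$.
\item[$(ii)$] $Q_P\eta(u)=-i\partial_u\eta(u)$.
\item[$(iii)$] $Q_{L_0}\partial_u\eta(u)=\frac12\partial_u\eta(u)$.
\end{itemize}
\end{lemma}
\begin{proof}
$(i)$ Consider $(Y'\psi_\delta(u')|e^{i\theta L_0}Ye^{-i\theta L_0}\psi_\delta(u))$. By Eq.~(\ref{gap}) its only negative frequency in $\theta$ comes from the intermediate state $\Omega$. This term is $O(\delta^{k_2})$, since $\langle Y\psi(u,\epsilon)\rangle$ is regular at $\epsilon=0$. The rotations fix the anchors, so the convergence is uniform in $\theta$ and the limit has no negative frequencies. This persists under differentiation in $u$, $\bar u'$ and under taking fluxes. As $Q_\xi$ has negative frequency, $Q_\xi\eta(u)$ is orthogonal to all $Y'\eta(u')$.

$(ii)$ Fix $Y$, $u_0$, $u_0'$, put $s=1/\delta$, and for real $u$ and $w\in\CC$ let
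$$\tau_s(u,w)=(Y\psi_\delta(u_0')|T_{uu}(u,0,w,\bar w)\psi_\delta(u_0)).$$
The closure of the null hyperplane $v=0$ in compactified Minkowski space is homologous to a Cauchy surface. So, up to a fixed constant, $\int\tau_s\,du\,d^2w$ is the matrix element of $P$. We use Lemma \ref{twoscale} to pass to the limit under this integral.

Put $\rho=1+|u|+|w|^2$. The denominator of $\tau_s$ has two kinds of factors. There are $n_1$ factors $(x-y)^2$ with $y$ a fixed point of one of the tubes, each of modulus comparable to $\rho$. There are $n_2$ factors $u\pm i(s+|w|^2)$, each of modulus comparable to $s+\rho$. We check the three hypotheses of the lemma.

For (a), use the chart $x'=(-1/u,\,v-w\bar w/u,\,w/u,\,\bar w/u)$, in which $T_{uu}=u^{-2}T'(\partial_ux',\partial_ux')$. Along $(\lambda u,0,\sqrt\lambda w,\sqrt\lambda\bar w)$ with $u\neq0$, the point $x'$ has a real limit and $\partial_ux'=O(1/\lambda)$. So $\tau_s=O(\lambda^{-4})$. Hypothesis (b) holds because the limit (\ref{omega}) exists.

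For (c), let $g_s(u,v,w,\bar w)=(su,v,\sqrt sw,\sqrt s\bar w)$. This is an element of $\SL_u$, under which $T_{uu}$ has weight $3$, and $g_s^{-1}\psi_\delta(u_0)$ is proportional to $B(u_0/s,i)$. For generic $x\in\tube$, Lemma \ref{order} with $j=1$ gives
$$\|T_{uu}(x)B(u_0/s,i)\|=O(\|B(u_0/s,i)\|).$$
So $\|T_{uu}(g_sx)\psi_\delta(u_0)\|=O(s^{-3})$, and the same bound holds for its scalar product with $Y\psi_\delta(u_0')$. This bounds the numerator, a polynomial in $x$ of bounded degree, on an open set of $x$. It therefore bounds it on $v=0$ as well, which is (c).

By dominated convergence the flux of $\omega_{u_0',u_0}(Y^\dagger T)$ through $v=0$ equals $-i\partial_{u_0}\omega_{u_0',u_0}(Y^\dagger)$. The bounds are locally uniform in $u_0$, $u_0'$, so we may differentiate $N$ times in each. By Lemma \ref{nopole} the integrand is then smooth on all of compactified Minkowski space, and the flux is the matrix element of $Q_P$.

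$(iii)$ Differentiate Lemma \ref{wave} and take for $Y$ the flux $Q_{L_1}$. We have $[L_{-1},L_1]=-2L_0$ and $[b_n,[a_n,L_1]]=P$. Using $(ii)$ we get
$$(\eta(u')|(2Q_{L_0}-1)Q_P\eta(u))=0.$$
Differentiating in $\bar u'$ we may replace $\eta(u')$ by $Q_P\eta(u)$. By $(i)$, Lemma \ref{weil} applies to $Q$ and $\eta(u)$. It gives $\chi=0$, and then $(2Q_{L_0}-1)Q_P\eta(u)=Q_{L_1}\chi=0$.
\end{proof}

Increasing $N$ by one, we may assume that $Q_{L_0}\eta(u)=\frac12\eta(u)$.

\begin{proposition}\label{massless}
The representation $Q$ on $\D$ contains a massless module generated from $\eta(i)$.
\end{proposition}
\begin{proof}
For a polynomial $f$ of degree at most two let $\ell_f$ be the operator $Q_\xi$ for the element $f(u)\partial_u$ of the complexified Lie algebra of $\SL_u$. The functional $\omega$ is covariant under the affine subgroup $u\mapsto\lambda u+c$ of $\SL_u$. So this subgroup acts unitarily on $\K$, geometrically on $T$, and by $\eta(p)\mapsto\lambda^\kappa\eta(\lambda p+c)$, where $\kappa=N+k_1/2$. By Lemma \ref{charges} $(ii)$ its translation generator equals $\ell_1$ on $\D$. Let $d$ be its dilation generator. Then $\theta=d-\ell_u$ is skew-symmetric and commutes with $Q$.

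The vectors $\eta_j(p)=(\ell_{(u-p)^2})^j\eta(p)$ transform in the same way, with $\kappa-j$ in place of $\kappa$. So $(\eta_j(p')|\eta_j(p))$ is a multiple of $(p-\bar p')^{2j-2\kappa}$. This must stay bounded under real translations of $p$, and hence $\eta_j=0$ for $j>\kappa$. Let $\zeta=\eta_j(i)$ be the last nonzero vector. Then
$$\ell_{(u-i)^2}\zeta=0,\qquad(\ell_{u-i}+\theta)\zeta=(\kappa-j)\zeta.$$
The symmetric operator $Q_{\bar L_0}=\ell_{(u^2+1)/2i}$ differs from $\ell_{u-i}$ by a multiple of $\ell_{(u-i)^2}$, and it commutes with $\theta$. Thus
$$0=\|(Q_{\bar L_0}-\kappa+j+\theta)\zeta\|^2=\|(Q_{\bar L_0}-\kappa+j)\zeta\|^2+\|\theta\zeta\|^2.$$
So $\zeta$ is an eigenvector of $Q_{\bar L_0}$, and $Q_{L_0}\zeta=\frac12\zeta$. The five root vectors lowering $L_0$ span an $\SL_u$-invariant space, so they annihilate $\zeta$. Together with $(u-i)^2\partial_u$ they span a maximal nilpotent subalgebra, which contains all elements lowering $H$.

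It remains to diagonalize $J$. Every vector of $\CC[Q_J]\zeta$ is annihilated by the raising operators of both compact ${\mathfrak{su}}(2)$ subalgebras. Their coroots act there as $\lambda_\pm=\kappa-j-\frac12\pm Q_J$. Unitarity gives $\lambda_\pm(\lambda_\pm-1)\cdots(\lambda_\pm-r)\geq0$ on this space for all $r\geq0$. The case $r=0$ shows that $Q_J$ is bounded, and the other cases show that $\lambda_\pm$ have integer spectrum. Hence a polynomial in $Q_J$ takes $\zeta$ to an eigenvector. This vector generates a unitary lowest weight module in which the least eigenvalue of $L_0$ is $\frac12$. Such a module is massless.
\end{proof}

\begin{proof}[Proof of Theorem \ref{exist}]
Let $S_h\subset\D$ be the module just found. For $r,r'\in S_h$ the functional $Y\mapsto(r'|Yr)$ is obtained from $\omega$ by derivatives and fluxes, so it is given by an insertion $\Phi(r',r)$. Since $T$ generates $V$, identities between insertions can be tested on products of $T$. The flux of $T$ around $x_*$ acts on $r$. The flux around $\bar x_*$ acts on the conjugate of $r'$, and seen from $\bar x_*$ these labels form the module $S_{-h}$. By Lemma \ref{nopole} there are no other poles. As the total flux vanishes, $\Phi$ is covariant under the stabilizer of the pair $(\bar x_*,x_*)$, which is connected.

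The group $\SL(4,\CC)$ is transitive on pairs of points which are not null separated. So $\Phi$ extends to a covariant family $F$ depending rationally on two points $z_1$, $z_2$. It satisfies (b) by construction. It satisfies (a) because one point can be moved by a conformal vector field vanishing to second order at the other. The poles of its correlation functions are conformally invariant. Hence a field can have a pole only on the cone of a point fixed by the stabilizer of $(z_1,z_2)$, that is, on the cone of $z_1$ or of $z_2$. Likewise a pole involving only $z_1$, $z_2$ lies on $(z_1-z_2)^2=0$. Thus $0\neq F\in\M(-h,h)$.
\end{proof}

\section{Back to local fields}\label{secBack}

We return to an arbitrary $V$ and its free subtheory $W$. Following \cite[Sect.~5.4]{CKLW}, let $T^W$ be the orthogonal projection of $T$ onto $W$, and put $T'=T-T^W$. Both are Hermitian conserved primary tensors. Let $Q^W_\xi$ and $Q'_\xi$ be their fluxes, acting on $V$.

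\begin{lemma}\label{split}
On $W$, and at each end of a massless multilocal field, $T^W$ has the same fluxes as $T$. The maps $Q^W$ and $Q'$ are commuting unitary representations of $\g$. Under them $W^\perp$ is a direct sum of products $R_1\otimes R_2$ of irreducible lowest weight modules.
\end{lemma}
\begin{proof}
In the first statement both fluxes are insertions belonging to $W$. They have the same correlation functions with the fields of $W$, because $T'\perp W$. So they agree by Lemma \ref{transfer}. In particular $T$ and $T^W$ have the same fluxes around $T^W$, which gives
$$[\xi,Q^W_{\xi'}]=Q^W_{[\xi,\xi']}=[Q^W_\xi,Q^W_{\xi'}].$$
Hence $Q^W$ and $Q'$ are commuting representations. They are unitary since the tensors are Hermitian, and they preserve $W$. The last statement follows because the $V_n$ are finite-dimensional and $H\geq0$.
\end{proof}

We now remove the massless constituents of a local field one at a time. For $a\in V$ put
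$$\Phi_k(a;m_1,\dots,m_k)=\alpha_{m_k}\cdots\alpha_{m_1}\big(e\otimes\dots\otimes e\otimes a(z_0)\big).$$
Here $\alpha_{m_i}$ is taken at $z_0$ in one end of the $i$-th copy of $e$. By (\ref{newend}), $\Phi_k$ has an end of type $(S^*)^{\otimes k}\otimes V$ at $z_0$. It also has $k$ massless ends $y_1,\dots,y_k$.

\begin{lemma}\label{finite}
For each $a\in V$ we have $\Phi_k(a;\cdot)=0$ when $k$ is large.
\end{lemma}
\begin{proof}
Take $z_0=0$ and $a\in V_n$. By Lemma \ref{contraction}, operations on two different massless ends commute as they do for free fields. The only nonzero graded commutator is that of $\alpha_m$ with $\alpha_m^\dagger$, and it is the contraction of the two ends.

There is a finite set $I$ such that $\alpha_m(e\otimes b(0))=0$ for all $m\notin I$ and $b\in V_n$. Since the $\alpha_m$ commute, it suffices to show, for each $m\in I$, that $\Phi_r(a;m,\dots,m)=0$ for some $r$.

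Define operators on $V$ by $N_{jl}b=\alpha_j^\dagger\alpha_l(e\otimes b(0))$, using Lemma \ref{ins} $(iv)$. The properties of $e$ in Theorem \ref{freepart} give
$$N_{jl}^*=N_{lj},\qquad[N_{jl},N_{j'l'}]=\delta_{lj'}N_{jl'}-\delta_{l'j}N_{j'l},$$
where all indices have the helicity of $s_m$. The operator $N_{mm}$ preserves $V_n$, so we may assume that $N_{mm}a=\nu a$. For distinct $j_1,\dots,j_r\notin I$ these relations give
$$\|N_{j_rm}\cdots N_{j_1m}a\|^2=\nu(\nu-1)\cdots(\nu-r+1)\|a\|^2.$$
So $\nu$ is a non-negative integer, and the vector vanishes for $r=\nu+1$. Up to sign this vector is $\alpha_{j_r}^\dagger\cdots\alpha_{j_1}^\dagger\Phi_r(a;m,\dots,m)$.

Now, a family vanishes if it has a massless end $y$ with only finitely many nonzero Laurent coefficients at $0$. Indeed its correlation functions then have no pole between $y$ and $T$. So all fluxes around $y$ are zero, and (b) together with $\g S=S$ shows that the family is zero. Apply this to $y_r$ with $j_1,\dots,j_{r-1}$ fixed, then to $y_{r-1}$, and so on. We obtain $\Phi_r(a;m,\dots,m)=0$.
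\end{proof}

\begin{proposition}\label{nomassless}
If $R_1\otimes R_2\subset W^\perp$ is as in Lemma \ref{split}, then $R_2$ is neither trivial nor massless.
\end{proposition}
\begin{proof}
Restrict $\Phi_k$ to $a\in R_1\otimes R_2$. By Lemma \ref{split}, the flux of $T^W$ around $z_0$ acts on the labels in $(S^*)^{\otimes k}\otimes R_1$, and that of $T'$ acts on $R_2$. So the vectors $a$ with $\Phi_k(a;\cdot)=0$ form a submodule. By Lemma \ref{finite} and irreducibility there is $k\geq0$ with $\Phi_k\neq0$ and $\Phi_{k+1}=0$.

The second condition says that, in the presence of $\Phi_k$, the ends of $e$ have no pole at $z_0$. By Theorem \ref{freepart} the same is true for all ends of all massless multilocal fields. It is then true for all fields of $W$, and in particular for $T^W$. So the flux of $T^W$ around $z_0$ vanishes. If we fix the labels in $(S^*)^{\otimes k}\otimes R_1$ suitably, $\Phi_k$ thus becomes a nonzero family $F$ with an end of type $R_2$ at $z_0$.

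If $R_2$ is massless, then $F\in\M_{k+1}$. If $R_2$ is trivial, then $F$ is independent of $z_0$ and $F\in\M_k$. In both cases $F$ belongs to $W$. But its correlation functions with fields of $W$ vanish, since it is built from copies of $e$ and one field of $W^\perp$. This contradicts Lemma \ref{transfer}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The vector $T'_{uu}(x_*)\in W^\perp$ has $Q^W_{L_0}+Q'_{L_0}=1$. By Prop.~\ref{nomassless} all eigenvalues of $Q'_{L_0}$ on $W^\perp$ exceed $\frac12$. So this vector has components only where $Q^W_{L_0}<\frac12$, that is, where $R_1$ is trivial. Hence $Q^W$ annihilates the whole module generated by $T'$.

It follows that $T'$ has no poles with any $b\in W$. Indeed, the total translation flux of $T^W$ vanishes, so
$$\partial_\mu\langle b(z)T'(y)Y\rangle=-\langle b(z)T'(y)Y_\mu\rangle,$$
where the derivative is in $z$ and $Y_\mu$ is a sum of products of fields. If there were a pole on $(z-y)^2=0$, choose $Y$ making its order maximal. The left side would then have a pole of higher order than the right side.

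Suppose that $T'\neq0$, and let $V'$ be the subtheory it generates. The tensor $T^W$ has no poles with the fields of $V'$. So $T'$ is a stress-energy tensor for $V'$. Also $Q^W=0$ on $V'$, which gives $V'\cap W=\CC\Omega$. By Theorem \ref{exist}, $V'$ has a nonzero massless multilocal field $F$ with one or two ends.

Regard $F$ as a family of insertions in $V$. By Lemma \ref{transfer} it is still covariant. Hence it is still multilocal, by the argument at the end of the proof of Theorem \ref{exist}. By Lemma \ref{transfer} it satisfies (a), and (b) for $T'$. It then satisfies (b) for $T$, since $T^W$ contributes no flux. So $F$ is a massless multilocal field of $V$. The Taylor coefficients of $\no F$ have positive energy and lie in $V'\cap W$, so they vanish. By Lemma \ref{positive}, $F=0$, a contradiction.

Thus $T'=0$, and $R_2$ is trivial in every summand of $W^\perp$. By Prop.~\ref{nomassless}, $W^\perp=0$. Theorem \ref{freepart} now gives $V=W\simeq\F(E)^G$.
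\end{proof}

The stress-energy tensor cannot be dropped from Theorem \ref{main}, since generalized free fields of suitable integer dimension are GCI. Our proof does not cover theories without one, because it relies on the saturation of the unitarity bound. We expect the following.

\begin{conjecture}
Every four-dimensional GCI theory is the fixed point subtheory, under a compact group, of a theory of generalized free fields.
\end{conjecture}

\appendix
\section{An estimate for rational functions with two scales}

Let $\rho=1+|u|+|w|^2$ on $\RR\times\CC$. For $s\geq1$ let $\tau_s=p_s/q_s$, where $p_s$ is a polynomial in $u,w,\bar w$. Assume that $|q_s|$ is bounded above and below by constant multiples of $\rho^{n_1}(s+\rho)^{n_2}$, uniformly in $s$.

\begin{lemma}\label{twoscale}
Suppose that for each $(u,w)$ in a nonempty open subset of $\{u\neq0\}$:
\begin{itemize}
\item[{\rm (a)}] $\tau_s(\lambda u,\sqrt\lambda w)=O(\lambda^{-3})$ as $\lambda\to\infty$, for each fixed large $s$;
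\item[{\rm (b)}] $\tau_s(u,w)=O(1)$ as $s\to\infty$;
\item[{\rm (c)}] $\tau_s(su,\sqrt sw)=O(s^{-3})$ as $s\to\infty$.
\end{itemize}
Then $|\tau_s|\leq C\rho^{-3}$ for all large $s$, with $C$ independent of $s$. This bound is integrable on $\RR\times\CC$.
\end{lemma}
\begin{proof}
Give $u$ degree $1$ and $w$, $\bar w$ degree $\frac12$. By (a), $p_s$ has degree at most $n_1+n_2-3$. So it lies in a fixed finite-dimensional space, and its coefficients are linear combinations of its values at finitely many points of the open set. Let $c(s)$ be the coefficient of a monomial of degree $d$, and put $l=d-n_1+3\leq n_2$. By (b), $c(s)=O(s^{n_2})$. By (c), applied to the rescaled polynomial, $c(s)=O(s^{n_2-l})$. The monomial contributes to $|\tau_s|$ at most a constant times
$$|c(s)|\,\rho^{l-3}(s+\rho)^{-n_2}.$$
This is $O(\rho^{-3})$, by the first bound if $l\leq0$ and by the second if $0<l\leq n_2$.
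\end{proof}

\end{document}
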